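\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sing}{\operatorname{Sing}}

\title[Jumps and vortices of fractional harmonic maps]{Jumps and vortices of minimizing\\ fractional harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study maps into a closed manifold that minimize the quadratic energy with kernel $|x-y|^{-n-s}$. For $s<1$ a jump has finite energy, and we show that minimizers can jump even when the target is connected.

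For an ellipsoid with semiaxes $\ell_1\le\ell_2\le\dots$ we find the exact threshold: singular sets of codimension one occur if and only if
$$\frac{\ell_2^2}{\ell_1^2}\ge\frac{\Gamma(\frac{1+s}2)\,\Gamma(\frac{1-s}4)^2}{\sqrt\pi\,\Gamma(1-\frac s2)\,\Gamma(\frac{1+s}4)^2}.$$
Otherwise the codimension is at least two. The proof rests on a sharp bound for the energy gained by inserting layers of intermediate values.

We also prove that $x/|x|$ is a minimizer for all $n\ge2$ and $s\in(0,2)$.
\end{abstract}

\maketitle

\section{Introduction}

Minimizers of the Dirichlet energy with values in a manifold can be discontinuous, but only on sets of codimension at least three~\cite{SU}. For energies of fractional order singularities are cheaper, and below order $1/2$ even a jump across a hypersurface has finite energy.

If the target consists of two points, jumps are the only possible transitions, and they are the nonlocal minimal surfaces of~\cite{CRS}. If the target is connected, a jump competes with continuous transitions. The purpose of this paper is to determine when it wins.
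\medskip

Let $N\subset\R^d$ be a smooth compact submanifold without boundary. For $s\in(0,2)$, an open set $\Omega\subset\R^n$ and $u:\R^n\to\R^d$, let
\begin{equation}\label{eq:energy}
\E(u,\Omega):=\frac{\gamma_{n,s}}2\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+s}}\,dx\,dy,
\end{equation}
where $\gamma_{n,s}$ is the normalizing constant of $(-\Delta)^{s/2}$.

\begin{definition}
A measurable map $u:\R^n\to N$ is a \emph{minimizer} in $\Omega$ if, for each open $\Omega'\Subset\Omega$, we have $\E(u,\Omega')<\infty$ and $\E(u,\Omega')\le\E(v,\Omega')$ for all $v:\R^n\to N$ equal to $u$ outside $\Omega'$. It is \emph{strict} if equality forces $v=u$ a.e. The set $\sing(u)$ consists of the points of $\Omega$ that have no neighborhood in which $u$ is continuous.
\end{definition}

These are the minimizing fractional harmonic maps of order $s/2$. Fractional harmonic maps were introduced by Da Lio and Rivi\`ere~\cite{DR} for $n=s=1$.

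For $s<1$ and $n=1$, Millot, Sire and Yu~\cite{MSY} proved that $\sing(u)$ is locally finite, and that it is empty if $N$ is a round sphere of positive dimension. For round spheres, Millot, Pegon and Schikorra~\cite{MPS} proved that $\dim\sing(u)\le n-2$ for all $n$ and $s$. These works leave two questions of optimality open.
\begin{itemize}
\item Do the singular points allowed in~\cite{MSY} occur for some connected target?
\item Is $x/|x|$ a minimizer? Millot and Pegon~\cite{MP} proved this for $n=2$ and $s=1$, and the question for the other orders is raised in~\cite{MPS}.
\end{itemize}
We answer both affirmatively.

\subsection{Jumps and the triangle inequality}

For distinct $a,b\in N$, the \emph{jump} $u_{a,b}$ equals $a$ in $\{x_1<0\}$ and $b$ in $\{x_1>0\}$. For $s\in(0,1)$, set
\[
\Lambda_s:=\frac{\Gamma(\frac{1+s}2)\,\Gamma(\frac{1-s}4)^2}{\sqrt\pi\,\Gamma(1-\frac s2)\,\Gamma(\frac{1+s}4)^2}.
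\]
We will see that $\Lambda_s>1$. Also, $\Lambda_s\to1$ as $s\searrow0$, and $(1-s)^2\Lambda_s\to16/\pi^2$ as $s\nearrow1$.

\begin{theorem}\label{thm:ellipsoid}
Let $n\ge1$, $d\ge2$, $s\in(0,1)$ and $N=\{p\in\R^d:\sum_ip_i^2/\ell_i^2=1\}$, where $0<\ell_1\le\dots\le\ell_d$.
\begin{enumerate}
\item If $\ell_2^2\ge\Lambda_s\ell_1^2$, then $\ell_1\sgn(x_1)e_1$ is a minimizer in $\R^n$. It is strict if $n\ge2$.
\item If $\ell_2^2<\Lambda_s\ell_1^2$, then every minimizer satisfies $\dim\sing(u)\le n-2$ if $n\ge2$, and $\sing(u)=\varnothing$ if $n=1$.
\end{enumerate}
\end{theorem}

Thus the regularity known for the circle fails for every other ellipse once $s$ is small. For the Dirichlet energy, thresholds given by Hardy's inequality are known for the point singularity of the equator map; see J\"ager--Kaul~\cite{JK} and Baldes~\cite{Baldes}.

Our starting point is an observation of Dipierro, Valdinoci and Vaughan~\cite{DVV} on three-phase nonlocal area functionals (see also~\cite{GM}). If the surface tensions violate the triangle inequality, a strip of the third phase of width $\eps$ lowers the energy of an interface by order $\eps^{1-s}$. We regard each point of $N$ as a phase, with surface tensions $|p-q|^2$. The triangle inequality fails for $a,p,b$ exactly when $p$ lies in the open ball with diameter $[a,b]$.

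To prove minimality, we use this idea in the opposite direction. We write the energy of one component of a competitor as an integral of the two-set functionals of~\cite{DVV}, and we show that for each of them a single strip achieves the largest possible gain. Hardy's inequality for the other components then compensates for the total gain.

For general targets, let $c:=(a+b)/2$, $\ell:=|b-a|/2$, $e:=(b-a)/|b-a|$ and
\[
S_\Lambda(a,b):=\big\{c+\ell(te+z):\ z\perp e,\ t^2+|z|^2/\Lambda<1\big\},
\]
so that $S_1(a,b)$ is the ball just mentioned. Let $d_N$ be the geodesic distance on $N$.

\begin{theorem}\label{thm:jump}
Let $n\ge1$, $s\in(0,1)$, and let $a,b\in N$ be distinct.
\begin{enumerate}
\item If $N\cap S_{\Lambda_s}(a,b)=\varnothing$, then $u_{a,b}$ is a minimizer in $\R^n$. It is strict if $n\ge2$.
\item If $u_{a,b}$ is a minimizer in $\R^n$, then
\[
N\cap S_1(a,b)=\varnothing\qquad\text{and}\qquad3(1-s)\,d_N(a,b)^2\ge s\,|a-b|^2.
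\]
\end{enumerate}
\end{theorem}

Jumps are the only obstruction to the bound $n-2$.

\begin{theorem}\label{thm:reg}
Let $s\in(0,1)$ and let $u$ be a minimizer in $\Omega$. Then $u$ is locally H\"older continuous in $\Omega\setminus\sing(u)$, and $\dim\sing(u)\le n-1$.

If no jump with values in $N$ is a minimizer, then $\dim\sing(u)\le n-2$ if $n\ge2$, and $\sing(u)=\varnothing$ if $n=1$.
\end{theorem}

\begin{remark}
For a general target there is a gap between the two parts of Theorem~\ref{thm:jump}, although $S_{\Lambda_s}$ tends to $S_1$ as $s\searrow0$. At the other end, let $N$ be connected and $\kappa:=\sup_{a\ne b}d_N(a,b)/|a-b|$. Then no jump is minimizing for $s>3\kappa^2/(3\kappa^2+1)$. This agrees with the relaxation of the surface tensions found in~\cite{DVV} as $s\nearrow1$, because on a connected manifold the relaxed tensions vanish.
\end{remark}

\subsection{Vortices}

The next result is the fractional version of the theorems of Brezis--Coron--Lieb~\cite{BCL} and Lin~\cite{Lin}.

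\begin{theorem}\label{thm:vortex}
Let $n\ge2$, $s\in(0,2)$ and $N=\Sph^{n-1}$. Then $u_*(x):=x/|x|$ is a strict minimizer in $\R^n$.
\end{theorem}

By Lemma~\ref{lem:cyl}, the planar vortex remains a minimizer when variables are added. Hence the bound $n-2$ in Theorem~\ref{thm:ellipsoid}(2) is attained for the circle.

The proof of Theorem~\ref{thm:vortex} does not use strips. We decompose the kernel instead of the surface tension, through the classical resolvent formula for fractional powers. This leads to a local Ginzburg--Landau functional with a nonsmooth potential, to which we adapt the division method of Mironescu~\cite{Mir}, Millot--Pisante~\cite{MPi} and Pisante~\cite{Pi}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects basic identities. In Section~\ref{sec:reduce} we construct competitors for jumps, and in Section~\ref{sec:below} we prove the lower bound which completes Theorem~\ref{thm:jump}. Theorems~\ref{thm:reg} and~\ref{thm:ellipsoid} are proved in Section~\ref{sec:reg}, and Theorem~\ref{thm:vortex} in Section~\ref{sec:vortex}. Until that last section we assume $s\in(0,1)$.

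\subsection{Notation}

We write
\[
[w]^2:=\E(w,\R^n)=\int|\xi|^s|\hat w(\xi)|^2\,d\xi
\]
and denote by $\langle\cdot,\cdot\rangle$ the bilinear form associated with $\E(\cdot,\R^n)$. The symmetric decreasing rearrangement of $g\ge0$ is $g^*$, and $\dim$ is the Hausdorff dimension. As in~\cite{DVV}, for disjoint sets $A$ and $B$,
\[
\per^s_\Omega(A,B):=\iint_{(A\times B)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dy}{|x-y|^{n+s}}.
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{Identities and inequalities for the energy}

If $\E(u,\Omega)<\infty$, $w=0$ outside $\Omega$ and $[w]<\infty$, then
\begin{equation}\label{eq:expand}
\E(u+w,\Omega)-\E(u,\Omega)=[w]^2+2\langle u,w\rangle=:D_u(w).
\end{equation}
For the rest of this subsection let $n=1$, $\gamma:=\gamma_{1,s}$, and
\[
\lambda:=\frac{2\gamma}s=\frac{2^s\,\Gamma(\frac{1+s}2)}{\sqrt\pi\,\Gamma(1-\frac s2)},\qquad H:=\frac{2^s\,\Gamma(\frac{1+s}4)^2}{\Gamma(\frac{1-s}4)^2}.
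\]
Thus $\Lambda_s=\lambda/H$. Direct integration gives
\begin{equation}\label{eq:linear}
\langle u_{a,b},w\rangle=\frac\lambda2\int_\R\frac{(b-a)\cdot w(x)\,\sgn x}{|x|^s}\,dx,\qquad[\chi_{(0,\eps)}]^2=\frac{\lambda\,\eps^{1-s}}{1-s}.
\end{equation}
We use two classical inequalities for compactly supported functions:
\begin{equation}\label{eq:hardy}
[z]^2\ge\big[\,|z|^*\big]^2\qquad\text{and}\qquad[\varphi]^2\ge H\int_\R\frac{\varphi^2}{|x|^s}\,dx.
\end{equation}
The first is the fractional P\'olya--Szeg\H{o} inequality~\cite{AL}. The second is Hardy's inequality, in which $H$ is the best constant for $\varphi\in C_c^\infty(\R)$, see~\cite{Herbst}. The choice $\varphi=\chi_{(-1,1)}$ shows that $\Lambda_s\ge2^s>1$.

Odd functions satisfy a better inequality.

\begin{lemma}\label{lem:odd}
If $w:\R\to\R$ is odd, then $[w]^2\ge\lambda\int_\R w^2|x|^{-s}\,dx$.
\end{lemma}

\begin{proof}
Since $|x-y|\le x+y$ for $x,y>0$,
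\begin{align*}
[w]^2&=\gamma\int_0^\infty\!\!\int_0^\infty\left(\frac{(w(x)-w(y))^2}{|x-y|^{1+s}}+\frac{(w(x)+w(y))^2}{(x+y)^{1+s}}\right)dx\,dy\\
&\ge4\gamma\int_0^\infty\!\!\int_0^\infty\frac{w(x)^2}{(x+y)^{1+s}}\,dy\,dx=2\lambda\int_0^\infty\frac{w(x)^2}{x^s}\,dx.\qedhere
\end{align*}
\end{proof}

\subsection{Cylindrical minimizers}

\begin{lemma}\label{lem:cyl}
Let $1\le k<n$, $u:\R^k\to N$, and $\bar u(x',x''):=u(x')$ for $(x',x'')\in\R^k\times\R^{n-k}$. Then $\bar u$ is a minimizer in $\R^n$ if and only if $u$ is a minimizer in $\R^k$. In this case $\bar u$ is strict.
\end{lemma}

\begin{proof}
Integrating the normalized kernel of $\R^n$ in $x''$ gives that of $\R^k$. So $\bar u$ has locally finite energy if and only if $u$ does. In that case, for compactly supported $w$ with $[w]<\infty$,
\[
\langle\bar u,w\rangle=\int\langle u,w(\cdot,x'')\rangle\,dx''.
\]
For smooth $w$ this follows from $\langle\bar u,w\rangle=\int\bar u\cdot(-\Delta)^{s/2}w$, and in general by density. Since $|\xi|^s>|\xi'|^s$ a.e., we obtain
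\[
D_{\bar u}(w)\ge\int D_u(w(\cdot,x''))\,dx'',
\]
with strict inequality unless $w=0$. This proves that $\bar u$ is a strict minimizer if $u$ is a minimizer.

Conversely, let $\bar u$ be a minimizer, let $u+w_0$ be a competitor for $u$, and set $w:=w_0(x')\chi_{B_R}(x'')$. Then $\bar u+w$ takes values in $N$. As $|\xi|^s\le|\xi'|^s+|\xi''|^s$,
\[
0\le D_{\bar u}(w)\le|B_R|\,D_u(w_0)+CR^{n-k-s}.
\]
We divide by $|B_R|$ and let $R\to\infty$.
\end{proof}

It is therefore enough to study jumps in dimension one, as we do in the next two sections.

\section{Reducing the energy of a jump}\label{sec:reduce}

We test a jump with a strip of one value, with a path in $N$, and with a small tangential variation.

\begin{proof}[Proof of Theorem~\ref{thm:jump}(2)]
Let $p\in N$, and replace $u_{a,b}$ by $p$ on $(0,\eps)$. By~\eqref{eq:expand} and~\eqref{eq:linear}, the energy changes by
\[
\frac{\lambda\,\eps^{1-s}}{1-s}\big(|p-b|^2+(b-a)\cdot(p-b)\big)=\frac{\lambda\,\eps^{1-s}}{1-s}\,(p-a)\cdot(p-b).
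\]
This is the one-dimensional strip computation of~\cite{DVV}. The result is negative when $p\in S_1(a,b)$, so $N\cap S_1(a,b)=\varnothing$.

For the second claim we may assume $L:=d_N(a,b)<\infty$. Let $v$ equal $u_{a,b}$ outside $[0,1]$ and follow a shortest path from $a$ to $b$ at constant speed on $[0,1]$. The energy changes by
\[
\gamma\int_0^\infty\left(\int_\R|v(x+h)-v(x)|^2\,dx-h|a-b|^2\right)\frac{dh}{h^{1+s}}.
\]
The inner integral is at most $h^2L^2$ for $h\le1$, and at most $h|a-b|^2+2L^2$ for $h>1$. Hence
\[
0\le\frac{L^2}{2-s}+\frac{2L^2}s-\frac{|a-b|^2}{1-s}\le\frac{3L^2}s-\frac{|a-b|^2}{1-s}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:unstable}
Let $N$ be the ellipsoid of Theorem~\ref{thm:ellipsoid}. If some jump is a minimizer, then $\ell_2^2\ge\Lambda_s\ell_1^2$.
\end{lemma}

\begin{proof}
Let $u_{a,b}$ be a minimizer. The ball $S_1(a,b)$ misses $N$, so $b-a$ is normal to $N$ at both $a$ and $b$. Distinct points of an ellipsoid with parallel normals are antipodal. Thus $a=-b$, the ball is centered at the origin, and $|b|=\ell_1$. After an isometry preserving $N$, we have $b=\ell_1e_1$.

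For $\varphi\in C_c^\infty(\R)$ and small $\delta$, consider the competitor
\[
\ell_1\sgn(x)\sqrt{1-\delta^2\varphi^2}\,e_1+\ell_2\,\delta\varphi\,e_2.
\]
The perturbation of the first component has fixed support and $BV$ norm $O(\delta^2)$, so its squared seminorm is $O(\delta^4)$. By~\eqref{eq:expand} and~\eqref{eq:linear}, the energy changes by
\[
\delta^2\left(\ell_2^2\,[\varphi]^2-\lambda\ell_1^2\int_\R\frac{\varphi^2}{|x|^s}\,dx\right)+O(\delta^4).
\]
This is nonnegative for every $\varphi$. Since $H$ is optimal in~\eqref{eq:hardy}, we get $\ell_2^2H\ge\lambda\ell_1^2$.
\end{proof}

\section{Bounding the gain of intermediate layers}\label{sec:below}

Fix a bounded open interval $I\ni0$. We first show that, for a given amount of the intermediate phase, a single strip is the best arrangement.

\begin{lemma}\label{lem:strip}
Let $A,B\subset\R$ be disjoint measurable sets that agree outside $I$ with $\R_-$ and $\R_+$, respectively. Let $m:=|\R\setminus(A\cup B)|$. Then
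\[
\per_I^s(A,B)-\per_I^s(\R_-,\R_+)\ge-\frac{m^{1-s}}{s(1-s)},
\]
with equality if $A$ and $B$ are half-lines.
\end{lemma}

\begin{proof}
Pairs of points outside $I$ are the same for both configurations. So the left side equals
\[
\int_0^\infty\big(|A\cap(B-h)|+|B\cap(A-h)|-h\big)\frac{dh}{h^{1+s}}.
\]
We have $\chi_A(x)\chi_B(x+h)\ge\chi_B(x+h)-\chi_{A^c}(x)$, and the right side has integral $h-m$. Therefore $|A\cap(B-h)|\ge(h-m)_+$, and the bracket is at least $-\min\{h,m\}$. Equality holds for half-lines. Integrating in $h$ gives the claim.
\end{proof}

Next we pass to a continuum of phases. The argument is related to the monotone rearrangement in~\cite{AB} and to the displacement convexity of fronts in~\cite{CCELM}.

\begin{proposition}\label{prop:gain}
Let $v:\R\to[-1,1]$ be measurable and equal to $\sgn$ outside $I$. Then
\[
\E(v,I)-\E(\sgn,I)\ge-\lambda\int_\R\frac{(1-v^2)^*(x)}{|x|^s}\,dx.
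\]
\end{proposition}

\begin{proof}
\underline{\textbf{Step 1}}. We decompose the energy. Let $T:=\{(t,t'):-1<t<t'<1\}$. For $-1\le p\le q\le1$ we have $(q-p)^2=2\,|\{(t,t')\in T:p\le t,\ t'\le q\}|$. Hence
\[
\E(v,I)=2\gamma\iint_T\per_I^s(\{v\le t\},\{v\ge t'\})\,dt\,dt'.
\]
Set $m_v(t,t'):=|\{t<v<t'\}|$. Lemma~\ref{lem:strip} gives
\begin{equation}\label{eq:layers}
\E(v,I)-\E(\sgn,I)\ge-\frac\lambda{1-s}\iint_Tm_v(t,t')^{1-s}\,dt\,dt',
\end{equation}
with equality if $v$ is nondecreasing.

\medskip
\underline{\textbf{Step 2}}. We symmetrize the layers. Enlarging $I$, we may assume that it is symmetric. Let $g:=(1-|v|)^*$ and $v^\#:=(1-g)\sgn$. The function $v^\#$ is odd and nondecreasing, and $|\{|v^\#|<t\}|=|\{|v|<t\}|$ for $t\le1$. Thus
\[
m_{v^\#}(t,t')=\tfrac12\big(m_v(t,t')+m_v(-t',-t)\big).
\]
The map $(t,t')\mapsto(-t',-t)$ preserves $T$, and $m\mapsto m^{1-s}$ is concave. So $\iint_Tm_v^{1-s}\le\iint_Tm_{v^\#}^{1-s}$. By~\eqref{eq:layers} and its equality case, $\E(v,I)\ge\E(v^\#,I)$.

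\medskip
\underline{\textbf{Conclusion}}. The function $v^\#-\sgn=-g\sgn$ is odd. By~\eqref{eq:expand}, \eqref{eq:linear} and Lemma~\ref{lem:odd},
\[
\E(v^\#,I)-\E(\sgn,I)=[g\sgn]^2-2\lambda\int_\R\frac g{|x|^s}\,dx\ge-\lambda\int_\R\frac{2g-g^2}{|x|^s}\,dx.
\]
Finally $2g-g^2=(1-v^2)^*$, because $t\mapsto2t-t^2$ is increasing on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}(1)]
By Lemma~\ref{lem:cyl}, we may take $n=1$. Write a competitor as $u=c+\ell(ve+z)$ with $z\perp e$, where $v=\sgn$ and $z=0$ outside $I$. Let $\bar v$ be the truncation of $v$ to $[-1,1]$. The assumption on $N$ gives $|z|^2\ge\Lambda_s(1-\bar v^2)$. By~\eqref{eq:hardy},
\[
[z]^2\ge H\int_\R\frac{(|z|^*)^2}{|x|^s}\,dx\ge\lambda\int_\R\frac{(1-\bar v^2)^*}{|x|^s}\,dx.
\]
Truncation does not increase the energy, so Proposition~\ref{prop:gain} yields
\[
\E(u,I)-\E(u_{a,b},I)\ge\ell^2\big(\E(\bar v,I)-\E(\sgn,I)+[z]^2\big)\ge0.\qedhere
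\]
\end{proof}

\section{Partial regularity}\label{sec:reg}

We follow the usual scheme for harmonic maps, as in~\cite{SU,MSY,MPS}. Since we need general targets in all dimensions, we include the proofs. They are short because, for $s<1$, maps can be glued along a sphere without interpolation.

\subsection{Compactness and decay}

\begin{lemma}\label{lem:glue}
Let $u$ be a minimizer in $B_3$ and let $v:\R^n\to N$. There is $\rho\in(1,2)$ such that
\[
\E(u,B_\rho)^{1/2}\le\E(v,B_\rho)^{1/2}+C\left(\int_{B_1^c}\frac{|u-v|^2}{|y|^{n+s}}\,dy\right)^{1/2},
\]
where $C=C(n,s)$.
\end{lemma}

\begin{proof}
Compare $u$ with the map equal to $v$ in $B_\rho$ and to $u$ outside. Minkowski's inequality gives
\[
\E(u,B_\rho)^{1/2}\le\E(v,B_\rho)^{1/2}+\left(\int|u-v|^2k_\rho\,dy\right)^{1/2},
\]
where $k_\rho(y):=\gamma_{n,s}\,\chi_{B_\rho^c}(y)\int_{B_\rho}|x-y|^{-n-s}dx$. We have $k_\rho(y)\le C(|y|-\rho)^{-s}$ for $|y|>\rho$, and $k_\rho(y)\le C|y|^{-n-s}$ for $|y|\ge3$. Since $s<1$, it follows that $\int_1^2k_\rho(y)\,d\rho\le C|y|^{-n-s}\chi_{B_1^c}(y)$. We choose $\rho$ by averaging.
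\end{proof}

\begin{lemma}\label{lem:compact}
Let $u_k$ be minimizers in $B_{R_k}$, with $R_k\to\infty$. Then a subsequence converges in $L^2_{\rm loc}(\R^n)$ to a minimizer in $\R^n$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:glue}, rescaled and with $v$ constant, gives $\E(u_k,B_r)\le Cr^{n-s}$ for $3r\le R_k$. So a subsequence converges a.e.\ and in $L^2_{\rm loc}$ to a map $u$ of locally finite energy.

Let $v$ be a competitor for $u$ of locally finite energy. By scaling, assume $v=u$ outside $B_1$. Then Lemma~\ref{lem:glue} gives $\E(u_k,B_{\rho_k})^{1/2}\le\E(v,B_{\rho_k})^{1/2}+o(1)$. Along a subsequence $\rho_k\to\rho\in[1,2]$, and Fatou's lemma yields $\E(u,B_\rho)\le\E(v,B_\rho)$.
\end{proof}

Define
\[
\omega_u(x,R):=\min_{q\in\R^d}\left(\frac1{|B_R|}\int_{B_R(x)}|u-q|^2\right)^{1/2},\qquad\Psi_u(x,r):=\sup_{R\ge r}\Big(\frac rR\Big)^{s/4}\omega_u(x,R).
\]
Since $N$ is bounded, $\Psi_u(x,r)$ is jointly continuous in $x$ and in $u\in L^2_{\rm loc}(\R^n;N)$.

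\begin{lemma}\label{lem:decay}
There are $\eps_0,\theta\in(0,\frac12)$, depending on $n$, $s$ and $N$, with the following property. If $u$ is a minimizer in $B_3$ and $\Psi_u(0,1)\le\eps_0$, then $\Psi_u(0,\theta)\le\frac12\Psi_u(0,1)$.
\end{lemma}

\begin{proof}
Fix $\theta$, and suppose that the conclusion fails for minimizers $u_k$ with $\eps_k:=\Psi_{u_k}(0,1)\to0$. The constants below do not depend on $\theta$.

Let $p_k\in N$ be a nearest point to the mean of $u_k$ on $B_1$, and set $w_k:=(u_k-p_k)/\eps_k$. Comparing means on dyadic balls gives $\int_{B_R}|w_k|^2\le CR^{n+s/2}$ for $R\ge1$. With Lemma~\ref{lem:glue} for $v=p_k$, we obtain
\[
\int_{\R^n}\frac{|w_k|^2}{(1+|y|)^{n+s}}\,dy+\E(w_k,B_1)\le C.
\]
Along a subsequence, $p_k\to p$, and $w_k\to w$ weakly in this weighted $L^2$ space and strongly in $L^2(B_1)$.

Let $P(q)$ be the orthogonal projection onto $T_qN$. Since $|w_k-P(p_k)w_k|\le C\eps_k|w_k|^2$, the limit $w$ takes values in $T_pN$. For $\phi\in C_c^\infty(B_1;\R^d)$, projecting $u_k+t\phi$ onto $N$ and differentiating at $t=0$ gives $\langle w_k,P(u_k)\phi\rangle=0$. Moreover,
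\[
\big[(P(u_k)-P(p_k))\phi\big]^2\le C_\phi\Big(\E(u_k,B_1)+\int_{B_1}|u_k-p_k|^2\Big)\to0.
\]
Hence $\int w_k\cdot P(p_k)(-\Delta)^{s/2}\phi\to0$, and so $(-\Delta)^{s/2}w=0$ in $B_1$. Interior estimates give $|\nabla w|\le C$ in $B_{1/2}$.

It follows that $\omega_{u_k}(0,R)\le(CR+o(1))\eps_k$ uniformly for $\theta\le R\le\frac12$. For $R\ge\frac12$ we have $\omega_{u_k}(0,R)\le CR^{s/4}\eps_k$. Therefore $\Psi_{u_k}(0,\theta)\le(C\theta^{s/4}+o(1))\eps_k$. This is a contradiction if $C\theta^{s/4}<\frac12$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

Suppose that $B_{3r}(x)\Subset\Omega$ and $\Psi_u(x,r)<\eps_0$. The same holds at nearby points. Iterating Lemma~\ref{lem:decay} and applying Campanato's criterion, we find that $u$ is H\"older continuous near $x$. Conversely, $\Psi_u(x,r)\to0$ as $r\to0$ if $u$ is continuous at $x$. Thus
\[
\sing(u)=\{x\in\Omega:\ \Psi_u(x,r)\ge\eps_0\text{ whenever }B_{3r}(x)\Subset\Omega\}.
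\]
In particular, limits of singular points are singular under the convergence of Lemma~\ref{lem:compact}.

Minimizers are stationary under inner variations, so the monotonicity formula of~\cite[Section~2]{MPS} applies; it does not involve the target. If $U$ is the Caffarelli--Silvestre extension of $u$ and $B_r\Subset\Omega$, this formula states that
\[
\Theta(r):=r^{s-n}\int_{B_r^+}x_{n+1}^{1-s}|\nabla U|^2\,dX
\]
is finite and that, for $\rho<r$,
\[
\Theta(r)-\Theta(\rho)=2\int_{B_r^+\setminus B_\rho^+}x_{n+1}^{1-s}\,\frac{|X\cdot\nabla U|^2}{|X|^{n+2-s}}\,dX.
\]
The extensions of a convergent blow-up sequence converge smoothly in the open half-space. By Fatou's lemma, every blow-up limit is therefore $0$-homogeneous.

We have now checked the hypotheses of Federer's dimension reduction~\cite[Appendix~A]{Simon}: compactness, homogeneity of blow-ups, and upper semicontinuity of singular sets. Its conclusion is that, if $\sing(u)\ne\varnothing$, there is a nonconstant $0$-homogeneous minimizer in $\R^n$ that is invariant under translations along a subspace of some dimension $k\ge\dim\sing(u)$. Necessarily $k\le n-1$. If $k=n-1$, this minimizer is a rotated jump. The theorem follows.\qed

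\subsection{Proof of Theorem~\ref{thm:ellipsoid}}

If $\ell_2^2\ge\Lambda_s\ell_1^2$, every $p\in N$ satisfies
\[
p_1^2+\frac1{\Lambda_s}\sum_{i\ge2}p_i^2\ge\ell_1^2\sum_{i\ge1}\frac{p_i^2}{\ell_i^2}=\ell_1^2.
\]
So Theorem~\ref{thm:jump}(1) applies with $b=-a=\ell_1e_1$. If $\ell_2^2<\Lambda_s\ell_1^2$, no jump is a minimizer, by Lemmas~\ref{lem:unstable} and~\ref{lem:cyl}, and Theorem~\ref{thm:reg} applies.\qed

\section{Minimality of the vortex}\label{sec:vortex}

In this section $n\ge2$ and $\sigma:=|\Sph^{n-1}|$.

\subsection{An auxiliary local functional}

For maps $v$ with values in $\R^n$, let
\[
e(v):=|\nabla v|^2+(1-|v|)^2,\qquad J(v,A):=\int_Ae(v)\,dx.
\]
Minimality for $J$ refers to compactly supported perturbations.

Let $v$ be a bounded minimizer of $J$, and choose a measurable unit vector field $u$ with $u\cdot v=|v|$. We have $(1-|q|)^2\le|q-u|^2$ for all $q$, with equality at $q=v$. So $v$ also minimizes $\int|\nabla v|^2+|v-u|^2$ for this fixed $u$, and
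\begin{equation}\label{eq:EL}
-\Delta v+v=u.
\end{equation}
Thus $v\in W^{2,p}_{\rm loc}$ for all $p<\infty$. Since $u\cdot\partial_iv=\partial_i|v|$ a.e., Pohozaev's identity holds on balls in the domain:
\begin{equation}\label{eq:poh}
(n-2)J(v,B_r)+2\int_{B_r}(1-|v|)^2=r\int_{\partial B_r}\big(e(v)-2|\partial_\nu v|^2\big).
\end{equation}
In particular, $r^{2-n}J(v,B_r(x))$ is nondecreasing in $r$.

Let $G$ be the kernel of $(1-\Delta)^{-1}$. It is positive, radially decreasing and exponentially decaying, and it has integral one. Set $V:=G*u_*$. Then $V\in C^1$, $V=f(|x|)u_*$, and
\begin{equation}\label{eq:f}
f''+\frac{n-1}rf'-\frac{n-1}{r^2}f=f-1.
\end{equation}
The matrix $\nabla V=G*D^2|x|$ is positive definite. So $f'>0$ on $[0,\infty)$, and $0<f<1$ on $(0,\infty)$. The function
\[
\operatorname{div}V=f'+(n-1)f/r=(n-1)\,G*|x|^{-1}
\]
is radially decreasing, and its mean over $B_r$ is $nf/r$. Hence $rf'\le f$, and so $(r^2/f)'>0$. Finally, Taylor expansion of $u_*$ and $\nabla u_*$ in the convolution gives, as $r\to\infty$,
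\begin{equation}\label{eq:asym}
1-f=O(r^{-2}),\qquad e(V)=(n-1)r^{-2}+O(r^{-4}).
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $v$ minimize $J$ in $\R^n$, with $|v|\le1$ and $v(0)=0$. If
\[
\liminf_{R\to\infty}\frac{J(v,B_R)}{J(V,B_R)}\le1,
\]
then $v=QV$ for an orthogonal matrix $Q$.
\end{lemma}

\begin{proof}
Let $w:=v/f$. By~\eqref{eq:EL} and~\eqref{eq:f},
\[
\Delta w+\frac{2f'}fw_r+\frac{n-1}{r^2}w=\frac{w-u}f.
\]
In polar coordinates $x=r\vartheta$, define
\[
\mathcal H(r):=\int_{\Sph^{n-1}}\Big(|\nabla_\vartheta w|^2-(n-1)|w|^2+\frac{r^2}f(1-|w|)^2-r^2|w_r|^2\Big)d\vartheta.
\]
This function is locally absolutely continuous, and $\partial_r(1-|w|)^2=2(w-u)\cdot w_r$ a.e. The equation for $w$ gives
\[
\mathcal H'(r)=\int_{\Sph^{n-1}}\left[\Big(2(n-2)r+\frac{4r^2f'}f\Big)|w_r|^2+\Big(\frac{r^2}f\Big)'(1-|w|)^2\right]d\vartheta\ge0.
\]
Since $v\in C^1$ and $v(0)=0$, as $r\to0$ we have $rw_r\to0$ uniformly and $w(r\vartheta)\to Q\vartheta$ in $C^1(\Sph^{n-1})$, where $Q:=\nabla v(0)/f'(0)$. Linear functions are eigenfunctions on the sphere with eigenvalue $n-1$. Hence $\mathcal H(0^+)=0$.

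To bound $\mathcal H$ from above, we use~\eqref{eq:asym} and
\[
(f-|v|)^2\le(1-|v|)^2+(1-f)^2,\qquad|w|^2\ge|v|^2\ge1-r(1-|v|)^2-\frac1r.
\]
For $r\ge1$ they give
\[
\mathcal H(r)\le\Big(1+\frac Cr\Big)r^2\int_{\Sph^{n-1}}e(v)(r\vartheta)\,d\vartheta-(n-1)\sigma+\frac Cr.
\]
If $\mathcal H$ were positive somewhere, there would be $h>0$ such that $r^2\int_{\Sph^{n-1}}e(v)\,d\vartheta\ge(n-1)\sigma+h$ for all large $r$. By~\eqref{eq:asym}, this contradicts the growth assumption.

So $\mathcal H\equiv0$, which forces $w_r=0$ and $|w|=1$. Therefore $w=Q\vartheta$ and $Q$ is orthogonal.
\end{proof}

\begin{proposition}\label{prop:V}
The map $V$ minimizes $J$ in $\R^n$.
\end{proposition}

\begin{proof}
For large $R$, let $v_R$ minimize $J(\cdot,B_R)$ among the maps equal to $V$ outside $B_R$. By truncation, $|v_R|\le1$. In $B_R$, the difference $v_R-V$ is bounded, has bounded Laplacian by~\eqref{eq:EL}, and has zero boundary values. Hence $v_R\in W^{2,p}(B_R)$, and $|\nabla v_R|\le C$ on $\R^n$ with $C$ independent of $R$.

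We will find zeros $x_R$ of $v_R$ such that a subsequence of $v_R(x_R+\cdot)$ converges locally uniformly to a map satisfying the hypotheses of Lemma~\ref{lem:rigid}. That limit is $QV$, so $V$ is a minimizer. We note that, for fixed compactly supported $\phi\in H^1$, the difference $J(v+\phi)-J(v)$ is continuous under locally uniform convergence with bounded gradients.

\medskip
\underline{\textbf{Step 1}}. Let $n\ge3$. By~\cite{Lin}, $u_*$ minimizes the Dirichlet energy in $B_1$ among $\Sph^{n-1}$-valued maps with the same trace. It is the only minimizer. Indeed, any other one, extended by $u_*$, is minimizing in $B_2$. It is then analytic outside a closed set of codimension at least three~\cite{SU}, and so it equals $u_*$.

By~\eqref{eq:asym}, the maps $\tilde v_R(x):=v_R(Rx)$ satisfy
\[
\int_{B_1}|\nabla\tilde v_R|^2+R^2(1-|\tilde v_R|)^2\le\int_{B_1}|\nabla u_*|^2+o(1).
\]
Consequently $\tilde v_R\to u_*$ strongly in $H^1(B_1)$, and the potential term tends to zero.

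Fix $\delta,\eta\in(0,\frac14)$ and put $\rho:=\eta\delta R$. By this convergence and the monotonicity formula,
\[
t^{2-n}J(v_R,B_t(x))\le C\eta^2+o(1)\qquad\text{for }0<t\le\rho\text{ and }\tfrac12\delta R\le|x|\le2\delta R.
\]
Take $\eta$ small and $R$ large. The case $t=1$ and the gradient bound give $|v_R|\ge\frac12$ on this annulus. By Poincar\'e's inequality, the mean of $v_R$ over $B_t(x)$ is then nonzero for $|x|=\delta R$ and $t\le\rho$. For $t=\rho$ this mean is close to $u_*(x)$. Hence $v_R$ has degree one on $\partial B_{\delta R}$, and it vanishes somewhere in $B_{\delta R}$.

As $\delta$ is arbitrary, there are zeros $x_R$ with $|x_R|=o(R)$. Any limit $v$ of $v_R(x_R+\cdot)$ minimizes $J$ in $\R^n$. By monotonicity, for all $r>0$,
\[
r^{2-n}J(v,B_r)\le\lim_{R\to\infty}(R-|x_R|)^{2-n}J(V,B_R)=\frac{(n-1)\sigma}{n-2}.
\]
This is the required growth bound.

\medskip
\underline{\textbf{Step 2}}. Let $n=2$. We use a simple form of the lower bounds in~\cite{BBH}.

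Identity~\eqref{eq:poh} on $B_R$ and~\eqref{eq:asym} give $\int_{\R^2}(1-|v_R|)^2\le C$. By the gradient bound, $\{|v_R|\le\frac12\}$ is covered by unit discs with centers $y_1,\dots,y_m\in B_R$, where $m$ is bounded independently of $R$. Since $v_R$ has degree one on $\partial B_R$, we may take $x_R:=y_1$ to be a zero.

Consider a circle of radius $r$ on which $v_R=\varrho e^{i\varphi}$ satisfies $\varrho\ge\frac12$ and has nonzero degree. On it,
\[
\varrho^2\varphi_\tau^2\ge\frac{2|\varphi_\tau|}r-\frac1{r^2\varrho^2},\qquad\frac1{r^2\varrho^2}\le\frac{1+6(1-\varrho)}{r^2}\le\frac1{r^2}+(1-\varrho)^2+\frac9{r^4},
\]
where $\varphi_\tau$ is the tangential derivative. So the integral of $e(v_R)$ over the circle is at least $2\pi/r-18\pi/r^3$.

Let $2\le\rho\le R$. Remove from $(\rho,R)$ the intervals $[\,|y_i-y_j|/4,\,4|y_i-y_j|\,]$. A bounded number of intervals $(r_1,r_2)$ remain, and $\sum\log(r_2/r_1)\ge\log(R/\rho)-C$. For each of them, any two centers are at distance at most $r_1/4$ or at least $4r_2$, so the centers split into clusters. The degrees of the clusters add up to one. Hence for some $j$, the map $v_R$ has modulus at least $\frac12$ and nonzero degree on the annulus $\{r_1<|x-y_j|<r_2\}$.

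Consecutive intervals are separated by a factor of at least $16$, so the annuli chosen in this way are pairwise disjoint. They lie in $B_{2R}\setminus B_{\rho/2}(x_R)$. Therefore
\[
J\big(v_R,B_{2R}\setminus B_{\rho/2}(x_R)\big)\ge2\pi\log(R/\rho)-C.
\]
On the other hand, $J(v_R,B_{2R})\le J(V,B_{2R})=2\pi\log R+O(1)$. We deduce that
\[
J(v_R,B_{\rho/2}(x_R))\le2\pi\log\rho+C,
\]
and that $\mu_R:=J(v_R,B_R)-J(V,B_R)$ is bounded from below.

The function $\mu_R$ is nonincreasing, so it has a finite limit $\mu_\infty$. No compactly supported perturbation in $\R^2$ lowers the energy of $v_R$ by more than $\mu_R-\mu_\infty$, which tends to zero. Thus any limit $v$ of $v_R(x_R+\cdot)$ minimizes $J$ in $\R^2$, and $J(v,B_r)\le2\pi\log r+C$ for $r\ge1$. This is the required growth bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vortex}}

The map $u_*$ has locally finite energy because $s<2\le n$. Let $u=u_*+w$ be $\Sph^{n-1}$-valued, with $w=0$ outside a ball $B$ and $\E(u,B)<\infty$. For $t>0$, set
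\[
\mathcal D_t(u):=\frac12\iint\big(|u(x)-u(y)|^2-|u_*(x)-u_*(y)|^2\big)\,t^{-n}G\Big(\frac{x-y}t\Big)\,dx\,dy.
\]
By scaling, $\int_0^\infty t^{-n-1-s}G(x/t)\,dt$ is a positive finite multiple of $|x|^{-n-s}$. Hence, for some $c>0$,
\begin{equation}\label{eq:subord}
\E(u,B)-\E(u_*,B)=c\int_0^\infty\mathcal D_t(u)\,\frac{dt}{t^{1+s}}.
\end{equation}
As $u_*$ is $0$-homogeneous, $\mathcal D_t(u)=t^n\mathcal D_1(u(t\,\cdot))$. It therefore suffices to prove that $\mathcal D_1(u)\ge0$ for every compactly supported perturbation $u$ of $u_*$, with equality only if $u=u_*$.

Let $\phi:=G*w$ and $v:=G*u=V+\phi$. Both $\phi$ and $\nabla\phi$ decay exponentially. Using $-\Delta\phi+\phi=w$ and $-\Delta V+V=u_*$, we find
\begin{align*}
\mathcal D_1(u)&=\int w\cdot(w-\phi)+2\int w\cdot(u_*-V)\\
&=\int\big(|\nabla v|^2+|v-u|^2-|\nabla V|^2-|V-u_*|^2\big)\ge\int\big(e(v)-e(V)\big).
\end{align*}
The inequality holds because $|v-u|\ge1-|v|\ge0$ and $|V-u_*|=1-|V|$. The last integral is nonnegative, by Proposition~\ref{prop:V} applied to cutoffs of $\phi$.

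Suppose that $\mathcal D_1(u)=0$. Then $v$ also minimizes $J$ in $\R^n$. It has the same energy growth as $V$. It has degree one on large spheres, so it vanishes at some point $x_0$. Lemma~\ref{lem:rigid} gives $v=QV(\cdot-x_0)$, and hence $u=(1-\Delta)v=Qu_*(\cdot-x_0)$. Since $u=u_*$ outside a ball, $Q$ is the identity and $x_0=0$. In view of~\eqref{eq:subord}, the proof is complete.\qed

\end{document}
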